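\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\K}{\mathcal K}
\newcommand{\p}{\mathfrak p}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{On the Ordinary Primes of Hypergeometric Galois Representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Supercongruence proofs of hypergeometric modularity take place at ordinary primes. For motives of weight at least three, however, it is rarely known that infinitely many ordinary primes exist. We prove that they exist for almost all hypergeometric Galois representations with lower parameters $1$, of any fixed length $n\ge3$ and at any fixed nonzero rational argument. Here the upper parameters are counted in $\frac1N\Z/\Z$ with $N=\lcm(1,\dots,L)$ and $L\to\infty$. For every large denominator $N$, we also show that most truncated hypergeometric series with a parameter $k/N$ are nonzero modulo $p$ on a set of primes of upper density close to one. Both results come from a theorem on the Hodge and conjugate filtrations of cyclic covers of an affine variety, which is proved with contiguous relations and an interpolation determinant.
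\end{abstract}

\maketitle

\section{Introduction}

A basic open problem in arithmetic geometry asks whether every motive over a number field has infinitely many primes of ordinary reduction. See \cite{MS} for a weak form of the conjecture and its consequences. Apart from CM motives, the standard known cases are elliptic curves \cite{Serre}, abelian surfaces \cite{Ogus82}, and K3 surfaces \cite{BZ}. The proofs combine divisibility of a Frobenius trace by $p$ with the Weil bound, and this comparison loses its force when the weight or the coefficient field is large. Suh \cite{Suh} studies how far it can be taken for Hilbert modular forms.

Ordinary primes are also important in hypergeometric modularity. The Explicit Hypergeometric Modularity Method of Allen, Grove, Long, and Tu \cite{HMM1} connects a character sum with a Fourier coefficient through a truncated hypergeometric series and Dwork's unit root \cite{Dwork}. The unit root exists only when the truncated series is nonzero modulo $p$. Grove \cite{Grove} used this method to prove several conjectures of Dawsey and McCarthy \cite{DM}, and ordinarity is an explicit hypothesis in \cite[Theorem 1.1]{HMM3}. The purpose of this article is to produce ordinary primes for hypergeometric data of arbitrary length. We use the following notation.

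Fix $n\ge3$ and $\lambda\in\Q^\times$. For $\alpha=(\alpha_1,\dots,\alpha_n)$ with $\alpha_i\in\Q\cap(0,1)$, consider the hypergeometric datum $\{\alpha,\{1,\dots,1\}\}$, and let $M$ be the least common denominator of $\alpha$. We call $\alpha$ \emph{admissible} if $\lambda\ne1$ or $\sum\alpha_i\notin\Z$. Let $\p\nmid M$ be a prime of $\Z[\zeta_M]$ at which $\lambda$ is a unit, with residue field $\F_q$. Let $A_i$ be the character of $\F_q^\times$ with $A_i(x)\equiv x^{(q-1)\alpha_i}\pmod\p$. The hypergeometric character sum is
\begin{equation}\label{eq:H}
H_q(\alpha;\lambda;\p)=\frac1{1-q}\sum_{\chi\in\widehat{\F_q^\times}}\chi((-1)^n\lambda)\prod_{i=1}^n\frac{g(A_i\chi)\,g(\overline\chi)}{-g(A_i)},
\end{equation}
where $g$ denotes the Gauss sum. For admissible $\alpha$, these sums are the Frobenius traces of a compatible system $\rho_\alpha$ of Galois representations over $\Q(\zeta_M)$ \cite{Katz}. It is pure of weight $n-1$, and its dimension is
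\[
m=n\quad\text{if }\lambda\ne1,\qquad m=n-1\quad\text{if }\lambda=1.
\]

Fix an embedding $\overline\Q\to\overline\Q_p$ for every prime $p$. A prime $\p\mid p$ is \emph{ordinary} for $\rho_\alpha$ if the Newton polygon of Frobenius at $\p$ equals the Hodge polygon, as made precise in Section \ref{sec:twisted}. For $\lambda\ne1$, this says that the Frobenius eigenvalues have the valuations of $1,q,\dots,q^{n-1}$. For the Dawsey--McCarthy data $\alpha=(r,a,1-a)$ at $\lambda=1$, it says that $H_q(\alpha;1;\p)$ is a $p$-adic unit.

Let $\Lambda(N)$ be the exponent of $(\Z/N\Z)^\times$, and fix a real number
\[
0<\kappa<\frac2{m^2+4}.
\]
The main result is the following.

\begin{theorem}\label{thm:main}
Fix $n\ge3$ and $\lambda\in\Q^\times$.
\begin{enumerate}
\item The number of admissible $\alpha\in\frac1N\Z^n$ for which $\rho_\alpha$ has only finitely many ordinary primes is $O(\Lambda(N)N^{n-\kappa})$.
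\item Fix $\alpha_2,\dots,\alpha_n$ as well, and let $\alpha=(r,\alpha_2,\dots,\alpha_n)$ be admissible, where $r$ has exact denominator $N$. Let $\varepsilon_p$ be the proportion of the primes above $p$ which are not ordinary for $\rho_\alpha$. Then
\[
\limsup_{X\to\infty}\frac1{\pi(X)}\sum_{p\le X}\varepsilon_p=O(\Lambda(N)N^{-\kappa}).
\]
In particular, the rational primes which lie below an ordinary prime have lower density at least $1-O(\Lambda(N)N^{-\kappa})$.
\end{enumerate}
The implied constants depend only on $n,\lambda,\kappa$, and in \textup{(2)} on $\alpha_2,\dots,\alpha_n$.
\end{theorem}

For $N=\lcm(1,\dots,L)$ we have $\Lambda(N)=N^{o(1)}$, by Lemma \ref{lem:carm}. The groups $\frac1N\Z/\Z$ for these $N$ exhaust $\Q/\Z$. With respect to this exhaustion, Theorem \ref{thm:main} says that almost all $\rho_\alpha$ have infinitely many ordinary primes, in every length $n\ge3$ and at every nonzero rational argument.

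\begin{remark}
Part (2) applies to the families $\{\{r,1/2,1/2\},\{1,1,1\}\}$ and $\{\{r,1/3,2/3\},\{1,1,1\}\}$ at $\lambda=1$, which underlie the functions $\mathbb K_2(r,1)$ and $\mathbb K_3(r,1)$ of \cite{HMM1,Grove}. For these families any $\kappa<1/4$ is allowed.
\end{remark}

The method also gives an elementary statement with no condition on $\Lambda(N)$. It concerns the truncated series
\[
F(\alpha;\lambda)_{p-1}=\sum_{j=0}^{p-1}\frac{(\alpha_1)_j\cdots(\alpha_n)_j}{j!^n}\lambda^j.
\]

\begin{corollary}\label{cor:trunc}
Fix $n\ge3$, $\lambda\in\Q^\times$, and $\alpha_2,\dots,\alpha_n\in\Q\cap(0,1)$. If $\lambda=1$, assume that $\alpha_2+\alpha_3=1$. For every $N$ and all but $O(N^{1-\kappa/2})$ of the integers $0<k<N$, the primes $p$ with
\[
F\big((k/N,\alpha_2,\dots,\alpha_n);\lambda\big)_{p-1}\not\equiv0\pmod p
\]
have upper density at least $1-N^{-\kappa/2}$.
\end{corollary}

\begin{remark}
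These results do not settle the ordinarity conjecture for hypergeometric motives. They say nothing about a given datum of small denominator. Further, we do not show that the ordinary primes can be taken of degree one, or that all primes above the same $p$ are ordinary at once.
\end{remark}

Most earlier results on ordinarity in large weight fix $p$ and concern the generic member of a family, as in \cite{Dwork,Wan}. The bound of Heath-Brown \cite{HB} for the zeros of a truncated series also has $p$ fixed. Such results allow an exceptional set which grows with $p$, so they give no information about a fixed motive as $p\to\infty$. In Theorem \ref{thm:main} the finite set of motives is fixed before $p$ grows.

The idea of the proof is as follows. Ordinarity means that the Hodge filtration is transverse to the conjugate filtration modulo $p$. The conjugate filtration depends only on the parameter modulo $p$, and the contiguous relations preserve it. We use these relations to move the Hodge filtration from $k/N$ to $k/N+j$ for $0\le j<J$. This gives about $NJ$ rational points on a Grassmannian, of logarithmic height only $O(J\log N)$. If transversality often fails at $p$, then many of these points lie on a common hyperplane modulo $p$ whenever their parameters are congruent. A determinant formed from the points is then divisible by a large power of $p$, and a zero estimate shows that it is nonzero.

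Interpolation determinants were introduced by Laurent \cite{Laurent}, and our zero estimate is a simple difference analog of Shidlovskii's lemma \cite{Shid}. Congruences modulo many primes were played against slow growth in a similar way by Perelli and Zannier \cite{PZ}. The compatibility of Frobenius with contiguity goes back to Dwork \cite{Boyarsky}.

The article is arranged as follows. Section \ref{sec:twisted} introduces twisted cohomology and states the general transversality result, Theorem \ref{thm:general}. Section \ref{sec:height} bounds the height of the contiguous relations, and Section \ref{sec:det} proves Theorem \ref{thm:general}. Its hypothesis is verified for hypergeometric data in Section \ref{sec:hyp}. Theorem \ref{thm:main} and Corollary \ref{cor:trunc} are proved in Sections \ref{sec:proof} and \ref{sec:trunc}.

\section{Twisted Cohomology and Ordinary Primes}\label{sec:twisted}

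\subsection{Twisted de Rham Complexes}
Let $U$ be a smooth affine variety over $\Q$ of dimension $w$, and let $f_1,\dots,f_d$ be units on $U$. Choose a smooth projective compactification $Y$ whose boundary $D=\sum D_i$ has simple normal crossings. For $a=(a_1,\dots,a_d)$, write $f^a=\prod f_j^{a_j}$ and $\nu_i(a)=\sum_ja_j\ord_{D_i}(f_j)$. We call $a\in\Q^d$ \emph{nonresonant} if no $\nu_i(a)$ is an integer, and we assume that such $a$ exist. For a divisor $E=\sum E_iD_i$, put
\[
\K(a,E)=\Big(\Omega^\bullet_Y(\log D)(E),\ d+\sum_ja_j\,d\log f_j\Big),\qquad E(a)=\sum_i\lfloor\nu_i(a)\rfloor D_i.
\]
We use two standard facts from \cite{EV86} and \cite[\S\S2--3]{EV}.
\begin{itemize}
\item[(i)] The inclusion $\K(a,E)\subset\K(a,E+D_i)$ is a quasi-isomorphism over any base on which $\nu_i(a)-E_i-1$ is invertible.
\item[(ii)] Let $a$ be nonresonant with denominator $M$, and let $\widetilde Y$ be the normalization of $Y$ in the cover $y^M=f^{Ma}$ of $U$. The logarithmic de Rham complex of $\widetilde Y$ pushes forward to $\bigoplus_{c\bmod M}\K(ca,E(ca))$, and its Hodge spectral sequence degenerates. The cohomology of $\K(a,E(a))$ lies in degree $w$, has dimension $m=|\chi(U(\CC))|$, and agrees with the corresponding cohomology with compact supports.
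\end{itemize}

Fix one nonresonant $a_0$ and put $E_0=E(a_0)$. By (ii), $H^l(Y,\Omega^j_Y(\log D)(E_0))=0$ for $j+l\ne w$. Choose $N_0$ so that $Y$, $D$, and the $f_j$ have good reduction over $\Z[1/N_0]$ and all these cohomology groups are free. If the $a_j$ are treated as variables, then $H^w(\K(a,E_0))$ is free of rank $m$ over $\Z[1/N_0][a]$ and commutes with base change. We fix a basis. For every $\Z[1/N_0]$-algebra $R$ and every $a\in R^d$, this gives an identification
\[
V(a):=H^w(\K(a,E_0))=R^m.
\]

For nonresonant $a\in\Q^d$, fact (i) identifies $V(a)$ with $H^w(\K(a,E(a)))$. Hence $V(a)=\Q^m$ has a Hodge filtration $F^\bullet(a)$. For $p\nmid N_0$ and $\bar a\in\F_p^d$, the \emph{conjugate filtration} on $V(\bar a)=\F_p^m$ is
\[
C_l(\bar a)=\operatorname{im}\big(H^w(\tau_{\le l}\K(\bar a,E_0))\to V(\bar a)\big).
\]
Two subspaces are transverse if their intersection has the least possible dimension. We say that $a$ is \emph{transverse at $p$} if the reduction of every $F^j(a)$ is transverse to every $C_l(a\bmod p)$. For fixed $a$ and large $p$, these are the Hodge and conjugate filtrations of $\K(a,E(a))$ modulo $p$, again by (i). Thus translating $a$ by an integer vector affects transversality at only finitely many primes. Finite sets of primes depending on $a$ are ignored throughout.

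\subsection{Contiguous Relations}
Fix a nonzero $v\in\Z^d$. Multiplication by $f^{-v}$ is an isomorphism $\K(a,E_0)\to\K(a+v,E_0+\dv f^v)$. The target and $\K(a+v,E_0)$ lie in a common complex $\K(a+v,E')$. By (i), there is a polynomial
\[
Q(a)=\prod_i\prod_{|l|\le l_0}(\nu_i(a)-l)
\]
such that both inclusions are quasi-isomorphisms wherever $Q(a)$ is invertible. We obtain the contiguity matrix
\[
B(a):V(a)\to V(a+v),\qquad B\in\mathrm{GL}_m\big(\Z[1/N_0][a,1/Q]\big).
\]
Quasi-isomorphisms respect the truncations $\tau_{\le l}$. Therefore
\begin{equation}\label{eq:horizontal}
B(\bar a)\,C_l(\bar a)=C_l(\bar a+v)\qquad\text{if }\bar a\in\F_p^d\text{ and }Q(\bar a)\ne0.
\end{equation}
Write $B_j(a)=B(a+(j-1)v)\cdots B(a)$. If the line $z+\Q v$ contains a nonresonant point, its \emph{contiguity group} is the Galois group \cite{vdPS} of the difference system $y(s+1)=B(z+sv)y(s)$ over $\CC(s)$.

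\begin{theorem}\label{thm:general}
There is a constant $C$, depending only on $U$, $Y$, the $f_j$, and $v$, with the following property. Let $N\ge2$ and $z\in\frac1N\Z^d\cap[0,1)^d$. Suppose that the line $z+\Q v$ contains a nonresonant point and that its contiguity group contains $\SL_m$. Let $Z_p$ be the set of $0\le k<N$ such that $z+\frac kNv$ is nonresonant and is not transverse at $p$. Then
\[
\limsup_{X\to\infty}\frac1{\pi(X)}\sum_{p\le X}|Z_p|\le C\,N^{1-2/(m^2+4)}\sqrt{\log N}.
\]
\end{theorem}

\subsection{From Transversality to Ordinarity}
Let $a$ be nonresonant with denominator $M$. Assume that for each $c\in(\Z/M\Z)^\times$ the filtration $F^\bullet(ca)$ has $m$ distinct jumps $\mu_1(c)<\dots<\mu_m(c)$. The \'etale cohomology of the cover in (ii) contains a compatible system $\rho_a$ over $\Q(\zeta_M)$ corresponding to $V(a)$.

For large $p$, the lattices $\mathcal V_c=H^w(\K(ca,E(ca))_{\Z_p})$ are summands of the logarithmic crystalline cohomology of $\widetilde Y$. Frobenius gives linear maps $\phi:\mathcal V_c\to\mathcal V_{pc}$. The primes $\p\mid p$ correspond bijectively to the cosets $\mathcal O$ of $\langle p\rangle$ in $(\Z/M\Z)^\times$. By the trace formula in rigid cohomology \cite{ELS,Shiho}, the Frobenius eigenvalues of $\rho_a$ at $\p$ are the eigenvalues of $\phi^{|\mathcal O|}$ on $\mathcal V_c$ for $c\in\mathcal O$. We call $\p$ \emph{ordinary} if their $p$-adic valuations are the numbers $\sum_{c\in\mathcal O}\mu_i(c)$ for $1\le i\le m$.

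\begin{lemma}\label{lem:ordinary}
Let $p$ be large in terms of $a$. If $ca$ is transverse at $p$ for every $c\in\mathcal O$, then $\p$ is ordinary.
\end{lemma}

\begin{proof}
We use Mazur's theorem \cite[Theorem 8.26]{BO}, whose logarithmic form is in \cite[\S7]{Ogus94}. It says that $F^j$ is the reduction of $\{x:\phi(x)\in p^j\mathcal V_{pc}\}$, and that $C_j$ is the reduction of $\mathcal V_{pc}\cap p^{-j}\phi(\mathcal V_c)$. Hence there are bases with $\phi(e_i)=p^{\mu_i(c)}e_i'$, in which the Hodge subspaces of $\mathcal V_c/p$ are $\langle e_{i+1},\dots,e_m\rangle$ and the conjugate subspaces of $\mathcal V_{pc}/p$ are $\langle e_1',\dots,e_i'\rangle$.

The map $p^{-\mu_1(c)-\dots-\mu_i(c)}\bigwedge^i\phi$ is integral and has rank one modulo $p$. Its image is the line attached to the conjugate subspace of dimension $i$. It is nonzero on the line attached to any subspace which is complementary to the Hodge subspace of dimension $m-i$. By transversality, the product of these maps around $\mathcal O$ is not nilpotent modulo $p$. So the sum of the $i$ smallest valuations of eigenvalues is $\sum_{c\in\mathcal O}(\mu_1(c)+\dots+\mu_i(c))$ for every $i$.
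\end{proof}

\section{The Height of the Contiguous Relations}\label{sec:height}

Multiplying out $B_J(a)$ gives the bound $O(J\log J)$ for its logarithmic height. We need a bound which is linear in $J$.

\begin{lemma}\label{lem:height}
There is a constant $C$ with the following property. Let $N\ge2$, let $a\in\frac1N\Z^d$ be nonresonant with $\|a\|_\infty\le1+\|v\|_\infty$, and let $J$ be large in terms of $a$ and $N$. For $0\le j\le J$, some nonzero multiple of $B_j(a)$ has integer entries of absolute value at most $N^{CJ}$.
\end{lemma}

\begin{proof}
By passing to the adjugate, it suffices to bound the entries of $B_j(a)^{-1}$, and their common denominator, by $N^{CJ}$.

\emph{The archimedean place.} Since $U$ is affine, the basis of $V(a)$ is represented by forms $\omega_l(a)$ on $U$ which are polynomial in $a$. Fix a compact deformation retract of $U(\CC)$. It supports a basis $\gamma_i$ of the homology twisted by $f^a$. The matrices
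\[
\Pi_j=\Big(\int_{\gamma_i}\omega_l(a+jv)\,f^{a+jv}\Big)_{i,l}
\]
satisfy $B_j(a)^{-1}=\Pi_0^{-1}\Pi_j$. As $f^v$ is bounded on the retract, the entries are $O_a(C^J)$.

\emph{Primes $p\nmid NN_0$.} Here we follow the pole reduction argument of \cite[\S2.2]{AKR}. Let $J'=J\max(1,\max_i|\nu_i(v)|)$. The map $B_j(a)^{-1}$ is induced by
\[
\K(a+jv,E_0)\cong\K(a,E_0-j\dv f^v)\subset\K(a,E_0+J'D)\supset\K(a,E_0).
\]
Let $\mathcal L$ be the least common multiple of the nonzero integers $N(\nu_i(a)-E_{0,i}-l)$, for all $i$ and $1\le l\le J'$.

Work over $\Z_{(p)}$, and consider a quotient $\K(a,E+J'D_i)/\K(a,E)$ with $E_i=E_{0,i}$. Locally, \'etale coordinates identify the completion of $\mathcal O_Y$ along $D_i$ with $\mathcal O_{D_i}[[x]]$, compatibly with the other components of $D$. Each of the units $f_1,\dots,f_d$ is then the product of a power of $x$, a function on $D_i$, and a series in $1+x\mathcal O_{D_i}[[x]]$. Powers of such series with exponents in $\Z_{(p)}$ have $p$-integral coefficients, so a change of trivialization removes them from the connection. The quotient complex now splits according to the powers of $x$. Up to shift, the summands are cones of multiplication by $\nu_i(a)-E_i-l$ for $1\le l\le J'$.

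It follows that $\mathcal L$ kills the cohomology sheaves of the quotient, and $\mathcal L^{w+1}$ kills its hypercohomology. Treating the $D_i$ one at a time, we find that $\mathcal L^CB_j(a)^{-1}$ is $p$-integral.

To estimate $\mathcal L$, consider nonzero integers $b+Nl$ for $1\le l\le J'$, with $b=O(N)$. Counting multiples of each power of a prime $p\nmid N$ gives
\[
\max_l\ord_p(b+Nl)\le\ord_p\lcm(1,\dots,J')+\sum_l\ord_p(b+Nl)-\ord_p(J'!).
\]
Multiply by $\log p$ and sum over $p\nmid N$. We have $\sum_l\log|b+Nl|-\log J'!=O(J\log N)$, and the primes dividing $N$ contribute $O(J\log N)$ to $\log J'!$. So the prime-to-$N$ part of $\mathcal L$ is at most $N^{CJ}$.

\emph{Primes $p\mid NN_0$.} The denominator of $B(a+lv)^{-1}$ divides a fixed power of
\[
NN_0\prod_i\prod_{|l'|\le l_0}N\big(\nu_i(a)-l'+l\nu_i(v)\big).
\]
A factor with $\nu_i(v)=0$ is a nonzero integer of size $O(N)$. For any other factor, the sum of its $p$-adic valuations over $0\le l<J$ is at most $J\ord_p(N\nu_i(v))+J+O_N(\log J)$. Together, these primes contribute at most $N^{CJ}$ to the denominator.
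\end{proof}

\section{The Proof of Theorem \ref{thm:general}}\label{sec:det}

We may assume that $N$ is large. Write $a_k=z+\frac kNv$, and let $I$ be the set of $0\le k<N$ for which $a_k$ is nonresonant. Its cardinality $N'$ satisfies $N'\ge N-\sum|\nu_i(v)|\ge N/2$.

Fix $1\le i\le m-1$. For $k\in I$, let $F_k\subset\Q^m$ be the member of $F^\bullet(a_k)$ of dimension $i$. If there is no such member, choose any subspace of that dimension. Let $Z_{p,i}$ be the set of $k\in I$ for which the reduction of $F_k$ is not transverse to some $C_l(a_k\bmod p)$. Since $Z_p\subset\bigcup_iZ_{p,i}$, it is enough to bound each $Z_{p,i}$.

\subsection{The Interpolation Matrix}
Let $e=i(m-i)$ be the dimension of the Grassmannian of $i$-planes. Let $R_t$ be the part of degree $t$ of its homogeneous coordinate ring in the Pl\"ucker embedding. Over any field this ring is a domain, and $h(t)=\dim R_t$ is a polynomial of degree $e$ which does not depend on the field. In characteristic zero, $R_t$ is an irreducible representation of $\SL_m$. Set
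\[
t=\lceil N^{1/(e+1)}\rceil,\qquad h=h(t),\qquad T=\sqrt{t\log N}.
\]
Then
\begin{equation}\label{eq:sizes}
ht\ll N,\qquad h(t)-h(t-1)\ll h/t.
\end{equation}
Choose monomials $\sigma_1,\dots,\sigma_h$ in the Pl\"ucker coordinates which form a basis of $R_t$ over $\Q$.

Now let $X\to\infty$ with $N$ and $z$ fixed, and put
\[
J=\left\lfloor\frac{hX}{TN}\right\rfloor.
\]
Constants implied by $\ll$ and $O$ do not depend on $N$ or $z$, unless marked by a subscript. For $y=k+Nj$ with $k\in I$ and $0\le j<J$, let $\xi_y$ be a primitive integral Pl\"ucker vector of $B_j(a_k)F_k$. Lemma \ref{lem:height} gives
\begin{equation}\label{eq:xi}
\log\|\xi_y\|_\infty\ll J\log N.
\end{equation}
For a positive integer $b$, consider the integer matrix with $N'J$ rows and $bh$ columns
\[
\mathcal M=\left(\binom yl\sigma_u(\xi_y)\right)_{y,\ (l,u)},\qquad0\le l<b,\quad1\le u\le h.
\]

\begin{lemma}\label{lem:zero}
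There is a constant $c_0$, independent of $J$ and $b$, such that the columns of $\mathcal M$ are linearly independent whenever $bh+c_0<N'(J-h)$.
\end{lemma}

\begin{proof}
A relation among the columns gives a nonzero $P(s,\xi)\in\Q[s]\otimes R_t$, of degree less than $b$ in $s$, with $P(y/N,\xi_y)=0$ for all $y$. Define
\[
P_l(s,\xi)=P\big(s+l,\,B_l(z+sv)\xi\big),\qquad l\ge0,
\]
where matrices act on Pl\"ucker vectors through $\bigwedge^i$. These are the successive shifts of $P$ in the difference module $\CC(s)\otimes R_t$. This module is irreducible, since the contiguity group contains $\SL_m$. Hence $P_0,\dots,P_{h-1}$ are linearly independent over $\CC(s)$.

Their determinant in the basis $\sigma_u$ is a nonzero rational function of $s$. Its numerator has degree at most $bh+c_0$, where $c_0\ge0$ depends only on $B$ and $t$. Take $y=k+Nj$ with $k\in I$ and $0\le j<J-h$. All coefficients of the $P_l$ are regular at $s=y/N$, and $B_l(z+sv)\xi_y$ is proportional to $\xi_{y+Nl}$. Thus $P_l(y/N,\xi_y)=0$ for $0\le l<h$. The vector $(\sigma_u(\xi_y))_u$ is nonzero, so the determinant vanishes at $y/N$. This gives $N'(J-h)$ zeros, which is too many.
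\end{proof}

Take the largest $b$ allowed by Lemma \ref{lem:zero}. Then
\[
bh=N'J-O_N(1),\qquad b\le NJ/h\le X/T<X.
\]
After deleting $O_N(1)$ rows of $\mathcal M$, we obtain a square matrix whose determinant $\Delta$ is a nonzero integer.

\subsection{The Size of the Determinant}
For large $X$ we have $NJ/b\le3h$. Hence each binomial coefficient in $\mathcal M$ is at most $(3NJ/b)^b\le(9h)^b$. By \eqref{eq:sizes} we have $tJ\ll X/T$. Together with \eqref{eq:xi}, this gives
\begin{equation}\label{eq:upper}
\log|\Delta|\ll NJ\big(\log(NJ)+b\log N+tJ\log N\big)\ll NJ\cdot\frac{X\log N}T.
\end{equation}

\subsection{The Divisibility of the Determinant}
Let $X<p\le2X$. For large $X$, the polynomial $Q(z+sv)$ is nonzero modulo $p$ and has $O(1)$ roots. Remove from $Z_{p,i}$ every $k$ for which $k/N+j$ reduces to a root for some $0\le j<J$. Each root accounts for at most $NJ/p+1$ values of $y=k+Nj$. So the number of indices removed is $O(h/T+1)=O(N/t)$.

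Call a row $y=k+Nj$ of the square matrix \emph{special} if $k$ is one of the remaining elements of $Z_{p,i}$. There are at least
\[
\big(|Z_{p,i}|-O(N/t)\big)J-O_N(1)
\]
special rows. We bound their rank modulo $p$ one residue class at a time.

Fix $\bar s\in\F_p$. Complete $C_\bullet(z+\bar sv)$ to a full flag, and let $C'$ be its member of dimension $m-i$. An $i$-plane complementary to $C'$ is transverse to every member of the flag. Now let $y=k+Nj$ be special with $y/N\equiv\bar s\pmod p$. The matrix $B_j(a_k)$ is invertible over $\Z_{(p)}$, and by \eqref{eq:horizontal} it carries $C_\bullet(a_k\bmod p)$ to $C_\bullet(z+\bar sv)$. Hence the reduction of $B_j(a_k)F_k$ meets $C'$ nontrivially. This means that $\xi_y\bmod p$ is a zero of a nonzero linear form $\ell\in R_1$ which depends only on $\bar s$.

Evaluation at $\xi_y\bmod p$ therefore factors through $R_t/\ell R_{t-1}$, which has dimension $h(t)-h(t-1)$. Further, since $b<p$, the numbers $\binom yl\bmod p$ depend only on $\bar s$. So the special rows in one residue class have rank at most $h(t)-h(t-1)$. By \eqref{eq:sizes}, all the special rows together have rank
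\[
\ll ph/t\ll NJ\,T/t
\]
modulo $p$. The valuation of an integer determinant is at least its corank modulo $p$. Thus
\begin{equation}\label{eq:lower}
\ord_p\Delta\ge NJ\left(\frac{|Z_{p,i}|}N-O\Big(\frac Tt\Big)\right).
\end{equation}

Multiply \eqref{eq:lower} by $\log p$, sum over $X<p\le2X$, and compare with \eqref{eq:upper}. For all large $X$ we obtain
\[
\sum_{X<p\le2X}\frac{|Z_{p,i}|}N\log p\ll X\left(\frac Tt+\frac{\log N}T\right)\ll XN^{-1/(2e+2)}\sqrt{\log N}.
\]
Since $e\le m^2/4$, we have $1/(2e+2)\ge2/(m^2+4)$. Summing over $i$ and over dyadic intervals proves Theorem \ref{thm:general}. \qed

\section{The Hypergeometric Family}\label{sec:hyp}

We now apply Section \ref{sec:twisted} with $d=n$, $w=n-1$, and
\[
U=\{x\in(\Gm\setminus\{1\})^n:x_1\cdots x_n=\lambda\},\qquad f_i=\frac1{1-x_i},\qquad v=(1,0,\dots,0).
\]
Writing $g(A_i\chi)g(\overline\chi)/g(A_i)$ as a Jacobi sum and summing over $\chi$ turns \eqref{eq:H} into
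\[
H_q(\alpha;\lambda;\p)=(-1)^{n-1}\sum_{x\in U(\F_q)}\prod_{i=1}^nA_i(f_i(x)).
\]
So the representation $\rho_\alpha$ of the introduction is the one attached to $a=\alpha$ in Section \ref{sec:twisted}.

\subsection{A Compactification}
Identify $\{x_1\cdots x_n=\lambda\}$ with a split torus. The coordinate hyperplanes cut its cocharacter space $\{u\in\mathbb R^n:\sum u_i=0\}$ into a projective fan whose rays are spanned by the vectors $e_i-e_j$. Choose a projective simplicial refinement with no new rays. It is smooth, because linearly independent roots of $A_{n-1}$ extend to a basis of the root lattice.

Each $x_i$ extends to a morphism from this toric variety to $\mathbb P^1$, and any $n-1$ of the $x_i$ are coordinates on the torus. It follows that the toric boundary and the divisors $\{x_i=1\}$ have normal crossings, except at $(1,\dots,1)$ when $\lambda=1$. In that case we blow up this point. Let $Y$ be the resulting variety. The numbers $\nu(\alpha)$ are
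\begin{equation}\label{eq:nu}
\begin{cases}
\alpha_i&\text{on the toric divisor with }x_i=\infty,\ x_j=0,\\
-\alpha_i&\text{on }\{x_i=1\},\\
-\sum_i\alpha_i&\text{on the exceptional divisor.}
\end{cases}
\end{equation}
Thus admissible data are nonresonant.

\subsection{The Differential Equation}
Let $\mathcal D$ be the ring of differential operators on $\Gm$, with coordinate $u$ and $\theta=u\,d/du$. Put
\[
\mathcal H_\alpha=\mathcal D\Big/\mathcal D\Big(\theta^n-u\prod_i(\theta+\alpha_i)\Big).
\]
If no $\alpha_i$ is an integer, this module is simple. It is the multiplicative convolution of the rank one modules generated by the functions $(1-x_i)^{-\alpha_i}$, with or without compact supports \cite[\S\S3.2, 5.3]{Katz}. By base change, $V(\alpha)$ is its fibre $\mathcal H_\alpha/(u-\lambda)\mathcal H_\alpha$. Explicitly,
\begin{equation}\label{eq:fibre}
V(\alpha)\otimes\CC\cong\CC[\theta]\Big/\Big\{\theta^nP(\theta-1)-\lambda P(\theta)\prod_i(\theta+\alpha_i):P\in\CC[\theta]\Big\}.
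\end{equation}
For admissible $\alpha$, comparison of leading terms shows that $1,\theta,\dots,\theta^{m-1}$ is a basis, with $m$ as in the introduction.

\begin{lemma}\label{lem:regular}
For admissible $\alpha$, the Hodge filtration of $V(\alpha)$ has $m$ distinct jumps. If $\lambda\ne1$, they are $0,1,\dots,n-1$.
\end{lemma}

\begin{proof}
Away from $u=1$, the module $\mathcal H_\alpha$ underlies a polarized complex variation of Hodge structure of rank $n$, with Hodge degrees between $0$ and $n-1$. Its monodromy at $0$ is a single unipotent block. The limit mixed Hodge structure then shows that each degree occurs once; see also \cite{Fedorov}. Since $\mathcal H_\alpha$ is a middle extension, the fibre cohomology with compact supports at $u=1$ injects into the nearby cycles. This map is a morphism of mixed Hodge structures, so each degree occurs at most once.
\end{proof}

\subsection{The Contiguity Group}

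\begin{proposition}\label{prop:group}
Let $n\ge3$ and $\alpha_2,\dots,\alpha_n\in\Q\setminus\Z$. The contiguity group $G$ of the line $(s,\alpha_2,\dots,\alpha_n)$ contains $\SL_m$.
\end{proposition}

\begin{proof}
We use the following facts from \cite[Chapters 1--2]{vdPS}. The group $G/G^0$ is cyclic, and its characters come from systems $y(s+1)=\zeta y(s)$ with $\zeta$ a root of unity. Further, after a rational change of basis the matrix of the system lies in $G(\CC(s))$.

\emph{The group $G^0$ acts irreducibly.} Integrate over $x_2,\dots,x_n$ first. This shows that our difference module is the Mellin transform \cite{LS}, tensored with $\CC(s)$, of a $\mathcal D$-module $\mathcal N$ on the torus with coordinate $f_1$. Away from $f_1=1$, the module $\mathcal N$ is the pullback of $\mathcal H_{(\alpha_2,\dots,\alpha_n)}$ by $u=\lambda/x_1$. It is extended by direct image across $f_1=1$, where $u=\infty$. The exponents there are not integers, so $\mathcal N$ is simple. Hence the difference module is simple, and it determines $\mathcal N$ as its unique simple $\mathcal D$-submodule.

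The local monodromy of $\mathcal N$ at $f_1=1$ has no invariants. At every other point of the torus it is trivial or a pseudoreflection, so it has invariants because $n-1\ge2$. Thus $\mathcal N$ is not isomorphic to a nontrivial multiplicative translate of itself. Translation by $\zeta$ corresponds to twisting the system by $\zeta^{\pm1}$. So the representation of $G$ is not isomorphic to its twist by any nontrivial character of $G/G^0$. By Clifford theory, $G^0$ acts irreducibly. In particular, it is reductive.

\emph{A cocharacter of $G^0$.} Right multiplication by $\theta+\alpha_1$ defines a nonzero map $\mathcal H_{\alpha+v}\to\mathcal H_\alpha$. By Schur's lemma over $\overline{\CC(s)}$, it induces $B^{-1}$ on the spaces \eqref{eq:fibre}, up to a scalar. Let $R=\CC[[s]]$ and $A(\theta)=\prod_{i\ge2}(\theta+\alpha_i)$. For $j\in\Z$, put
\[
W_j=R[\theta]\big/\{\theta^nP(\theta-1)-\lambda(\theta+s+j)A(\theta)P(\theta):P\in R[\theta]\}.
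\]
The operator on $P$ is injective modulo $s$. Indeed, the divisor of $P(\theta)/P(\theta-1)$ has degree zero on each coset of $\Z$, whereas $A$ has nonintegral roots. Hence $W_j$ is torsion-free.

Let $W_j^0$ be the span of $1,\theta,\dots,\theta^{m-1}$. If $\lambda\ne1$, then $W_j=W_j^0$. If $\lambda=1$, the relation for $P=\theta^l$ has leading coefficient $-(s+j+l+\sum_{i\ge2}\alpha_i)$. So $W_j/W_j^0$ has length at most one, and it vanishes for large positive $j$.

Evaluation at $\theta=-s-j$ shows that the map $\theta+s+j:W_{j+1}\to W_j$ has cokernel $R/(s+j)^n$. For large $j$, the composite $W_j^0=W_j\to W_{-j}$ therefore has cokernel $R/s^n$. With respect to the lattices $W_j^0$ and $W_{-j}^0$, its elementary divisors have exponents
\begin{equation}\label{eq:weights}
(n,0,\dots,0),\qquad(n-1,0,\dots,0),\qquad\text{or}\qquad(n,0,\dots,0,-1).
\end{equation}
A fixed rational change of basis is regular and invertible at $s=\pm j$ when $j$ is large, so it does not affect these exponents. Up to a common shift, they are therefore the exponents of an element of $G(\CC((s)))$. By the Cartan decomposition, $G^0$ has a cocharacter with weights \eqref{eq:weights}, up to a common shift.

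\emph{Conclusion.} We finish with Gabber's torus trick \cite[Chapter 1]{Katz}. Consider the adjoint action of this cocharacter. Since $n\ge3$, the off-diagonal entries of the first row have weights at least $2$, those of the first column have weights at most $-2$, and all others have weights in $\{-1,0,1\}$. The Lie algebra of $G$ is a sum of weight spaces, so it is normalized by $\operatorname{diag}(1,0,\dots,0)$. Its derived algebra is semisimple and irreducible, and hence contains $\operatorname{diag}(m-1,-1,\dots,-1)$. By Kostant's theorem \cite[Theorem 1.1]{Katz}, the only irreducible semisimple Lie algebra containing this element is $\mathfrak{sl}_m$.
\end{proof}

\section{The Proof of Theorem \ref{thm:main}}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We regard the parameters modulo $\Z$. Conjugates of admissible data are admissible, so Lemma \ref{lem:regular} allows us to use Lemma \ref{lem:ordinary}.

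For (1), let $S_p$ be the set of admissible $\alpha\in(\frac1N\Z/\Z)^n$ which are not transverse at $p$. The admissible data lie on at most $N^{n-1}$ lines in the direction $v$. Theorem \ref{thm:general} applies to each line by Proposition \ref{prop:group}, with the same constant. Thus
\[
\limsup_{X\to\infty}\frac1{\pi(X)}\sum_{p\le X}|S_p|\ll N^{n-\kappa}.
\]
Let $S$ be the set of admissible $\alpha$ with only finitely many ordinary primes. For large $p$ and $\alpha\in S$, Lemma \ref{lem:ordinary} gives $p^j\alpha\in S_p$ for some $0\le j<\Lambda(N)$. Hence $|S|\le\Lambda(N)|S_p|$ for all large $p$, and (1) follows by averaging.

For (2), let $M_0$ be the least common denominator of $\alpha_2,\dots,\alpha_n$, so that $M=\lcm(M_0,N)$. The $\varphi(M)$ conjugates of $\alpha$ lie on at most $\varphi(M_0)$ lines in the direction $v$. Let $n_p$ be the number of conjugates which are not transverse at $p$. There are at least $\varphi(M)/\Lambda(M)$ primes above $p$, and at most $n_p$ of them are not ordinary by Lemma \ref{lem:ordinary}. Therefore
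\[
\varepsilon_p\le\frac{\Lambda(M)}{\varphi(M)}\,n_p.
\]
Apply Theorem \ref{thm:general} to each of these lines, with $M$ in place of $N$. The result follows because $\Lambda(M)\le\Lambda(M_0)\Lambda(N)$ and $\varphi(M)=M^{1-o(1)}$.
\end{proof}

It remains to verify the estimate for $\Lambda$ used in the introduction.

\begin{lemma}\label{lem:carm}
If $N=\lcm(1,\dots,L)$, then $\Lambda(N)=N^{o(1)}$ as $L\to\infty$.
\end{lemma}

\begin{proof}
We have $\log N\sim L$. The number $\Lambda(N)$ divides the least common multiple of the numbers $\ell^{j-1}(\ell-1)$ over prime powers $\ell^j\le L$. Fix $K\ge2$. The prime powers up to $L/K$ contribute $O(L/K)$ to $\log\Lambda(N)$, and the proper prime powers contribute $o(L)$. For large $L$, a prime $\ell'>L/K$ can divide $\Lambda(N)$ only if $j\ell'+1$ is a prime at most $L$ for some $j\le K$. By Brun's sieve there are $O_K(L/\log^2L)$ such primes, and they contribute $o(L)$. Now let $K\to\infty$.
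\end{proof}

\section{Truncated Hypergeometric Series}\label{sec:trunc}

Finally, we identify the truncated series with one of the transversality conditions.

\begin{proof}[Proof of Corollary \ref{cor:trunc}]
Let $\alpha=(k/N,\alpha_2,\dots,\alpha_n)$. It is admissible. If $\lambda=1$, the assumption $\alpha_2+\alpha_3=1$ gives $\sum\alpha_i<n-1$, but admissibility may fail for at most one $k$, which we discard.

Let $\omega$ be the invariant top form on the torus $x_1\cdots x_n=\lambda$. As a logarithmic form on $Y$, it has orders $0$, $1$, and $n-1$ along the three kinds of divisor in \eqref{eq:nu}. Hence it is a section of $\Omega_Y^{n-1}(\log D)(E(\alpha))$. By Lemma \ref{lem:regular}, the form $f^\alpha\omega$ spans $F^{n-1}(\alpha)$. The same holds for every conjugate of $\alpha$.

For large $p$, write $\alpha_i=p\alpha_i'-u_i$ with integers $0\le u_i<p$ and $\alpha'$ conjugate to $\alpha$. Then
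\[
f^\alpha\omega=(f^{\alpha'})^p\prod_i(1-x_i)^{u_i}\,\omega.
\]
On the torus, the Cartier operator kills $x_1^{j_1}\cdots x_n^{j_n}\omega$ unless all the $j_i$ are congruent modulo $p$. Here $0\le j_i<p$, so only the terms with $j_1=\dots=j_n$ remain. The image of $f^\alpha\omega$ is therefore
\[
\sum_{j=0}^{p-1}\lambda^j\prod_i(-1)^j\binom{u_i}j\cdot f^{\alpha'}\omega=F(\alpha;\lambda)_{p-1}\cdot f^{\alpha'}\omega.
\]
The Cartier operator identifies $V(\alpha\bmod p)/C_{n-2}$ with the line spanned by $f^{\alpha'}\omega$. If the truncated series vanishes modulo $p$, then the line $F^{n-1}$ lies in the hyperplane $C_{n-2}$, so $\alpha$ is not transverse at $p$.

Let $\delta_k$ be the lower density of the primes at which the truncated series vanishes. Apply Proposition \ref{prop:group} and Theorem \ref{thm:general} with denominator $M_0N$, where $M_0$ is a common denominator of $\alpha_2,\dots,\alpha_n$. A sum of lower limits is at most the upper limit of the sum, so $\sum_k\delta_k\ll N^{1-\kappa}$. Hence $\delta_k\le N^{-\kappa/2}$ for all but $O(N^{1-\kappa/2})$ values of $k$.
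\end{proof}

\begin{remark}
For $\alpha=(r,a,1-a)$ and $\lambda=1$, this proof shows that $F^2\ne0$ for every conjugate. By complex conjugation, the Hodge jumps are always $0$ and $2$. This justifies the description of ordinary primes for the Dawsey--McCarthy data given in the introduction.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AKR} T. Abbott, K. Kedlaya, and D. Roe, \emph{Bounding Picard numbers of surfaces using $p$-adic cohomology}, S\'emin. Congr. 21 (2010), 125--159.

\bibitem{HMM1} M. Allen, B. Grove, L. Long, and F.-T. Tu, \emph{The explicit hypergeometric-modularity method I}, Adv. Math. 478 (2025), 110411.

\bibitem{BO} P. Berthelot and A. Ogus, \emph{Notes on Crystalline Cohomology}, Princeton University Press, 1978.

\bibitem{BZ} F. Bogomolov and Yu. Zarhin, \emph{Ordinary reduction of K3 surfaces}, Cent. Eur. J. Math. 7 (2009), 206--213.

\bibitem{DM} M. L. Dawsey and D. McCarthy, \emph{Hypergeometric functions over finite fields and modular forms: a survey and new conjectures}, Oper. Theory Adv. Appl. 285 (2021), 41--56.

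\bibitem{Dwork} B. Dwork, \emph{$p$-adic cycles}, Publ. Math. IH\'ES 37 (1969), 27--115.

\bibitem{Boyarsky} B. Dwork, \emph{On the Boyarsky principle}, Amer. J. Math. 105 (1983), 115--156.

\bibitem{EV86} H. Esnault and E. Viehweg, \emph{Logarithmic de Rham complexes and vanishing theorems}, Invent. Math. 86 (1986), 161--194.

\bibitem{EV} H. Esnault and E. Viehweg, \emph{Lectures on Vanishing Theorems}, DMV Seminar 20, Birkh\"auser, 1992.

\bibitem{ELS} J.-Y. \'Etesse and B. Le Stum, \emph{Fonctions $L$ associ\'ees aux $F$-isocristaux surconvergents I}, Math. Ann. 296 (1993), 557--576.

\bibitem{Fedorov} R. Fedorov, \emph{Variations of Hodge structures for hypergeometric differential operators and parabolic Higgs bundles}, Int. Math. Res. Not. (2018), 5583--5608.

\bibitem{Grove} B. Grove, \emph{On some hypergeometric modularity conjectures of Dawsey and McCarthy}, arXiv:2507.19971.

\bibitem{HMM3} B. Grove, L. Long, E. Rosen, and F.-T. Tu, \emph{The explicit hypergeometric modularity method III}, arXiv:2607.25173.

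\bibitem{HB} D. R. Heath-Brown, \emph{An estimate for Heilbronn's exponential sum}, Progr. Math. 139 (1996), 451--463.

\bibitem{Katz} N. Katz, \emph{Exponential Sums and Differential Equations}, Ann. of Math. Stud. 124, Princeton University Press, 1990.

\bibitem{Laurent} M. Laurent, \emph{Sur quelques r\'esultats r\'ecents de transcendance}, Ast\'erisque 198--200 (1991), 209--230.

\bibitem{LS} F. Loeser and C. Sabbah, \emph{\'Equations aux diff\'erences finies et d\'eterminants d'int\'egrales de fonctions multiformes}, Comment. Math. Helv. 66 (1991), 458--503.

\bibitem{MS} M. Musta\c t\u a and V. Srinivas, \emph{Ordinary varieties and the comparison between multiplier ideals and test ideals}, Nagoya Math. J. 204 (2011), 125--157.

\bibitem{Ogus82} A. Ogus, \emph{Hodge cycles and crystalline cohomology}, in Lecture Notes in Math. 900, Springer, 1982, 357--414.

\bibitem{Ogus94} A. Ogus, \emph{$F$-crystals, Griffiths transversality, and the Hodge decomposition}, Ast\'erisque 221 (1994).

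\bibitem{PZ} A. Perelli and U. Zannier, \emph{On recurrent mod $p$ sequences}, J. Reine Angew. Math. 348 (1984), 135--146.

\bibitem{vdPS} M. van der Put and M. Singer, \emph{Galois Theory of Difference Equations}, Lecture Notes in Math. 1666, Springer, 1997.

\bibitem{Serre} J.-P. Serre, \emph{Quelques applications du th\'eor\`eme de densit\'e de Chebotarev}, Publ. Math. IH\'ES 54 (1981), 123--201.

\bibitem{Shid} A. B. Shidlovskii, \emph{Transcendental Numbers}, de Gruyter, 1989.

\bibitem{Shiho} A. Shiho, \emph{Crystalline fundamental groups II: log convergent cohomology and rigid cohomology}, J. Math. Sci. Univ. Tokyo 9 (2002), 1--163.

\bibitem{Suh} J. Suh, \emph{Ordinary primes in Hilbert modular varieties}, Compos. Math. 156 (2020), 647--678.

\bibitem{Wan} D. Wan, \emph{Newton polygons of zeta functions and $L$ functions}, Ann. of Math. 137 (1993), 249--293.

\end{thebibliography}

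\end{document}
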